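\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}

\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\mc}{mc}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dt}{\bullet}

\begin{document}
\title{A converse to the Kodaira-Saito vanishing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which complexes of coherent sheaves on projective space are graded pieces of the de Rham complex of a complex mixed Hodge module. They are exactly those that satisfy the conclusion of the Kodaira-Saito vanishing theorem. On an arbitrary smooth variety, the only local restriction on such a complex is its length. The Hodge modules are built from nilpotent Higgs fields on trivial bundles, with logarithmic poles along $n+2$ hyperplanes of $\PP^n$.
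\end{abstract}
\maketitle

Let $M$ be a mixed Hodge module on a projective variety $X$, and let $G=Gr_F^p\DR(M)$ be a graded piece of its de Rham complex. Saito \cite[prop 2.33]{saito} proved that for $L$ ample,
\begin{equation}\label{eq:KS}
H^i(X,G\otimes L)=0\ \text{ for } i>0,\qquad H^i(X,G\otimes L^{-1})=0\ \text{ for } i<0 .
\end{equation}
The same conclusion is now known for many other complexes. Arapura \cite{arapura} proved it, by reduction to positive characteristic, for the de Rham complex of any semistable nilpotent Higgs bundle with vanishing Chern classes. Arapura, Hao and Li \cite{ahl} treated parabolic Higgs bundles, and there is a version for irregular Hodge filtrations \cite{sabbah}.

These results leave open how much of the Hodge theory is captured by \eqref{eq:KS}. One expects it to be a small part. The extreme graded piece has many further properties, such as semipositivity \cite[thm 2]{arapura} and Koll\'ar's splitting theorem \cite{kollar}. It is natural to look for further properties of the other pieces too.

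The main result of this paper is that on projective space there are none. \emph{Every} bounded complex of coherent sheaves on $\PP^n$ satisfying \eqref{eq:KS} is isomorphic to $Gr_F^p\DR(M)$ for a complex mixed Hodge module $M$. No twist is needed, and no direct summand has to be discarded. In particular, the complexes in Arapura's theorem become graded de Rham complexes of Hodge modules once they are pushed forward to projective space, whether or not the Higgs bundle comes from a variation of Hodge structure. We also prove a local form of the converse on any smooth variety, and two numerical complements.

Here is the idea. Let $D\subset \PP^n$ be a union of $n+2$ general hyperplanes, and let $j$ be the inclusion of its complement. A graded module over the homogeneous coordinate ring defines a Higgs field on a trivial bundle with poles along $D$. This Higgs bundle comes from a variation of mixed Hodge structure $V$, and a graded piece of its de Rham complex is Beilinson's resolution \cite{beilinson1}. It follows that $G$ comes from a \emph{complex} of Hodge modules in two ways, one using $j_!$ and one using $j_*$. The first half of \eqref{eq:KS} says that the former has negligible cohomology in positive degrees. The second half says that the latter has negligible cohomology in negative degrees. The product of the $n+2$ residues allows us to splice the two together, and the cohomology of the spliced complex in degree zero is $M$.

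The closest earlier results that we know are those of Deopurkar and Patel \cite{dp}, who obtain every vector bundle on a curve, up to a twist, from a branched cover, and of Eisenbud and Schreyer \cite{es1,es2}, who build cohomology tables from direct images of line bundles. The description of $\Omega^1(\log D)$ that we use is due to Dolgachev and Kapranov \cite{dk}. Comparing $j_!$ with $j_*$ by means of logarithms of monodromy is an idea of Beilinson \cite{beilinson3}. The limits of our results are spelled out in the last section.

\section{Statement of the main results}

Varieties are defined over $\C$. A \emph{complex mixed Hodge module} means an algebraic real mixed Hodge module with an action of $\C$. Its filtered $D$-module splits into two eigenspaces, and we retain the one on which the two actions of $\C$ agree. Saito's functors and theorems carry over by functoriality, and a rational mixed Hodge module gives a complex one with the same filtered $D$-module. From now on, ``Hodge module'' means complex mixed Hodge module.

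On a smooth $n$-fold $X$, the complex $\DR(M)$ sits in degrees $-n,\ldots,0$, and $F$ is indexed so that
$$Gr_F^p\DR(\C_X[n])=\Omega_X^p[n-p].$$
A Tate twist changes $p$ at will, so we put
$$\Phi=Gr_F^0\DR .$$
This is a triangulated functor from bounded complexes of Hodge modules to the bounded derived category $D^b(X)$ of coherent sheaves. It commutes with duality, proper direct image and \'etale pullback; see \cite{saito,schnell}.

\begin{thm}\label{thm:main}
Let $n\ge 1$ and $G\in D^b(\PP^n)$. The following are equivalent.
\begin{enumerate}
\item[(a)] $G\cong\Phi(M)$ for a Hodge module $M$ on $\PP^n$.
\item[(b)] $H^i(G(t))=0$ and $H^{-i}(G(-t))=0$ for all $i>0$ and $t>0$.
\item[(c)] The vanishing in (b) holds for all $i>0$ and $1\le t\le n+1$.
\end{enumerate}
In this case $M$ can be chosen so that its composition factors are Tate twists of constant modules on linear subspaces. If $G$ is defined over $\Q$, then $M$ can be chosen to be a rational mixed Hodge module.
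\end{thm}

For example, $\OO_Z(m)$ is of the form $\Phi(M)$ for any closed subscheme $Z\subset\PP^n$, however nonreduced, when $m\gg0$. The theorem also shows that the complexes $\Phi(M)$ on $\PP^n$ are closed under extensions and direct summands in $D^b(\PP^n)$.

\begin{cor}\label{cor:higgs}
Let $f:X\to\PP^n$ be a finite morphism, and let $G\in D^b(X)$ satisfy \eqref{eq:KS} for all ample $L$. Then $f_*G\cong \Phi(M)$ for a Hodge module $M$ on $\PP^n$.

This applies when $X$ is smooth of dimension $d$, $(E,\theta)$ is a semistable nilpotent Higgs bundle with vanishing Chern classes and logarithmic poles along a simple normal crossing divisor $D_X$, and $G=(\Omega_X^\dt(\log D_X)\otimes E,\theta)[d]$.
\end{cor}

\begin{proof}
The first statement follows from theorem \ref{thm:main} and the projection formula. For the Higgs complex, the first half of \eqref{eq:KS} is \cite[thm 1]{arapura}. By Serre duality, the second half is \cite[thm 3]{arapura} applied to the dual Higgs bundle.
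\end{proof}

Say that a complex has \emph{amplitude in $[-n,0]$} if it is locally isomorphic to a complex of vector bundles placed in those degrees.

\begin{thm}\label{thm:local}
Let $X$ be a smooth variety of dimension $n\ge1$, and let $G\in D^b(X)$. The following are equivalent.
\begin{enumerate}
\item[(a)] Every point has a Zariski neighbourhood on which $G\cong\Phi(M)$ for some Hodge module $M$.
\item[(b)] $G$ has amplitude in $[-n,0]$.
\end{enumerate}
If $X$ is affine, these hold if and only if $G$ is a direct summand of $\Phi(M)$ for a Hodge module $M$ on $X$.
\end{thm}

The modules in theorem \ref{thm:main} are mixed. For sheaves, purity imposes no further linear inequalities on the dimensions of twisted cohomology groups.

\begin{thm}\label{thm:pure}
Let $\cF$ be a coherent sheaf on $\PP^n$ with $H^i(\cF(t))=0$ for all $i,t>0$. There are countably many pure Hodge modules $M_\alpha$ of geometric origin, and real numbers $q_\alpha>0$, such that
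$$h^i(\cF(t))=\sum_\alpha q_\alpha\, h^i(\Phi(M_\alpha)(t))\qquad\text{for all } i,t\in\Z .$$
If $\cF$ is a vector bundle, one module and one rational coefficient suffice.
\end{thm}

The last theorem describes the numerical constraints on all the graded pieces taken together. Let
$$\mc(M)=\sum_p\,[Gr_F^p\DR(M)]\,y^p\in K_0(\PP^n)[y^{\pm1}].$$
Up to the sign of $y$, this is the motivic Chern class of \cite{bsy}.

\begin{thm}\label{thm:cone}
The classes $\mc(M)$ of Hodge modules on $\PP^n$ are exactly the sums
$$\sum_{k=0}^n c_k(y)\,\mc(\C_{\PP^k}[k]),$$
where the $c_k$ are Laurent polynomials with nonnegative integer coefficients.
\end{thm}

Positivity statements of this kind are familiar in Schubert calculus \cite{amss,ssw}, and our proof uses generic vanishing in the manner of \cite{ssw}.

\begin{cor}\label{cor:hopf}
Let $M$ be a Hodge module on $\PP^n$ with support of dimension $m+c$. Let $i:X\to\PP^n$ be the intersection of $c$ general hypersurfaces of degrees $d_1,\ldots,d_c$, where $\sum(d_a-1)\ge m+1$. Then
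$$\chi\bigl(Gr_F^p\DR(i^*M[-c])\bigr)\ge0\qquad\text{for all }p.$$
\end{cor}

Arapura, Maxim and Wang \cite{amw} conjecture that $(-1)^{m-p}\chi(\Omega^p_Y)\ge 0$ for a smooth projective $m$-fold $Y$ with nef cotangent bundle. Taking $M$ constant on a smooth subvariety, the corollary confirms this for the general high degree complete intersections with ample cotangent bundle of \cite{bd}, in any ambient variety.

\section{Proof of theorem \ref{thm:main}}

Let $W\subset\C^{n+2}$ be the hyperplane $z_0+\cdots+z_{n+1}=0$, and let $\PP=\PP^n$ be the space of lines in $W$. Its homogeneous coordinate ring is
$$S=\C[z_0,\ldots,z_{n+1}]/(z_0+\cdots+z_{n+1}).$$
The hyperplanes $H_i=\{z_i=0\}$ are in general position. Put
$$D=\sum H_i,\qquad \delta=z_0\cdots z_{n+1},\qquad j:U=\PP-D\to\PP .$$
We use $\delta$ to identify $\OO(D)$ with $\OO(n+2)$.

\begin{lemma}[\cite{dk}]\label{lemma:euler}
The map $w\mapsto\sum w_i\,dz_i/z_i$ gives an exact sequence
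$$0\to\OO(-1)\to W\otimes\OO\to\Omega^1_\PP(\log D)\to0,$$
in which $\OO(-1)$ is the tautological subbundle.
\end{lemma}

\begin{proof}
The form descends to $\PP$ because $\sum w_i=0$. At any point, at least two coordinates $z_a,z_b$ are nonzero. The forms $d\log(z_i/z_a)$ with $i\ne a,b$ are then a local basis of $\Omega^1_\PP(\log D)$. So the map is surjective, and its kernel is a line subbundle. At a point $[z]\in U$, the vector $w=z$ goes to $\sum dz_i=0$. Thus the kernel agrees with $\OO(-1)$ over $U$, and hence everywhere.
\end{proof}

Let $N=\bigoplus N_t$ be a finite dimensional graded $S$-module. To separate operators from functions, write $x_i$ for the action of $z_i$ on $N$. The $x_i$ commute and have sum zero, so
$$\theta=\sum_i x_i\otimes\frac{dz_i}{z_i}$$
is a nilpotent logarithmic Higgs field on $N\otimes\OO_\PP$. One graded piece of its de Rham complex is
$$K(N)=\bigl[\,N_0\otimes\OO\xrightarrow{\theta}N_1\otimes\Omega^1_\PP(\log D)\xrightarrow{\theta}\cdots\xrightarrow{\theta} N_n\otimes\Omega^n_\PP(\log D)\,\bigr],$$
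which we place in degrees $-n,\ldots,0$.

\begin{prop}\label{prop:beilinson}
Let $\cF$ be a coherent sheaf with $H^i(\cF(t))=0$ for $i>0$ and $1\le t\le n+1$. Suppose that $N$ agrees with $\bigoplus_t H^0(\cF(t+1))$ in degrees $0\le t\le n$. Then there is a quasi-isomorphism $K(N)\to\cF(D)$, natural in $\cF$.
\end{prop}

\begin{proof}
Consider the section $\sum z_i\boxtimes dz_i/z_i$ of $\OO(1)\boxtimes\Omega^1_\PP(\log D)$ on $\PP\times\PP$. By lemma \ref{lemma:euler}, its value at $([w],[z])$ is the class of $w$ in $W/\C z$. So its zero scheme is the diagonal $\Delta$, and the Koszul complex
$$\OO\to\OO(1)\boxtimes\Omega^1_\PP(\log D)\to\cdots\to\OO(n)\boxtimes\Omega_\PP^n(\log D)$$
resolves $\OO_\Delta(n+1)$. All these sheaves are flat over the first factor, so the resolution stays exact after tensoring with $\cF(1)\boxtimes\OO$. Now push forward to the second factor. By hypothesis there are no higher direct images, and we obtain the resolution $K(N)$ of $\cF(n+2)$.
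\end{proof}

The Higgs bundle above comes from a variation of mixed Hodge structure $V_N$ on $U$. Its flat bundle is $(N\otimes\OO_U,\,d+\theta)$, and its filtrations are
$$F^{-t}=\bigoplus_{s\le t}N_s\otimes\OO_U,\qquad \mathcal W_{-2t}=\mathcal W_{-2t+1}=\bigoplus_{s\ge t}N_s\otimes\OO_U .$$
If $N$ is defined over $\Q$ or $\mathbb R$, the rational or real structure is given by the flat sections
$$\exp\Bigl(-\sum x_i\log z_i\Bigr)\cdot\bigoplus_t(2\pi\sqrt{-1})^tN_t .$$
A general $N$ is treated as a real module with an action of $\C$. The weight graded quotients of $V_N$ are the constant variations $N_t\otimes\C(t)$. The Deligne extension is $N\otimes\OO_\PP$, both filtrations extend to it in the evident way, and the residues $x_i$ lower weights by $2$. So $V_N$ is an admissible unipotent variation \cite{hz}.

We regard $V_N$ as a Hodge module on $U$, and omit the shift $[n]$ from the notation. Since $j$ is an affine open immersion, the functors $N\mapsto j_!V_N$ and $N\mapsto j_*V_N$ are exact. By \cite[3.11]{saito}, the filtered de Rham complex of $j_*V_N$ is computed by the logarithmic complex of the Deligne extension, and that of $j_!V_N$ by its twist by $-D$. Thus
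\begin{equation}\label{eq:log}
\Phi(j_*V_N)\cong K(N),\qquad \Phi(j_!V_N)\cong K(N)(-D),
\end{equation}
by isomorphisms which are the identity over $U$.

When $G$ is a sheaf, \eqref{eq:log} and proposition \ref{prop:beilinson} already prove the theorem. For complexes we need to compare the two extensions.

Call a Hodge module \emph{negligible} if $\Phi$ vanishes on each of its composition factors. Negligible modules are closed under subquotients and extensions, and $\Phi$ vanishes on them. Consequently, if $C^\dt$ is a bounded complex with $H^a(C^\dt)$ negligible for $a\ne0$, then $\Phi(C^\dt)\cong\Phi(H^0(C^\dt))$.

\begin{lemma}\label{lemma:negl}
If $N_0=\cdots=N_n=0$, then $j_!V_N$ and $j_*V_N$ are negligible.
\end{lemma}

\begin{proof}
By exactness, we may assume that $N=\C$ is placed in a single degree $t\notin[0,n]$. Let $\Lambda$ run over $\PP$ and the nonempty intersections of the $H_i$, and put $k=\dim\Lambda$. The composition factors of $j_!V_N$ are the modules $\C_\Lambda(t)[k]$, and those of $j_*V_N$ are the modules $\C_\Lambda(t-n+k)[k]$. We have
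$$\Phi(\C_\Lambda(s)[k])=\Omega_\Lambda^s[k-s],$$
which vanishes unless $0\le s\le k$. Neither $s=t$ nor $s=t-n+k$ is in that range.
\end{proof}

Multiplication by $\delta$ is an endomorphism of the local system underlying $V_N$. It therefore acts on the perverse sheaves underlying $j_!V_N$ and $j_*V_N$.

\begin{lemma}\label{lemma:delta}
The kernel and cokernel of the canonical map $j_!V_N\to j_*V_N$ are annihilated by $\delta$.
\end{lemma}

\begin{proof}
Work near a point lying on exactly the hyperplanes $H_i$ with $i\in I$. A perverse sheaf constructible for the normal crossing stratification is described by its spaces of iterated vanishing cycles $E_J$, for $J\subseteq I$, and the passage to these spaces is exact and faithful \cite{ggm}. For both $j_!V_N$ and $j_*V_N$, each $E_J$ is the space of multivalued flat sections, which is $N$. The canonical map acts on $E_J$ by $\prod_{i\in J}(T_i-1)$, where $T_i=\exp(-2\pi\sqrt{-1}\,x_i)$. This operator is $\prod_{i\in J}x_i$ times an invertible polynomial in the $x_i$. It divides $\delta$, so $\delta$ annihilates its kernel and cokernel.
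\end{proof}

Let $\mathcal L$ be the category of finite direct sums of line bundles $\OO(m)$ with $m\ge1$. For a vector bundle $Q$, put
$$N(Q)=\bigoplus_{t\le 2n+2}H^0(Q(t+1)),$$
regarded as a quotient of the full module of twisted sections. This is finite dimensional. For $Q\in\mathcal L$, define
$$A(Q)=j_*V_{N(Q(-D))},\qquad B(Q)=\operatorname{im}\bigl(j_!V_{N(Q)}\to j_*V_{N(Q)}\bigr).$$
Both are Hodge submodules of $j_*V_{N(Q)}$, and both are additive functors of $Q$.

\begin{lemma}\label{lemma:AB}
Let $Q\in\mathcal L$.
\begin{enumerate}
\item The kernel of $j_!V_{N(Q)}\to B(Q)$ is negligible, and $\Phi(B(Q))\cong Q$ naturally in $Q$.
\item $A(Q)\subseteq B(Q)$.
\item The map $\Phi(A(Q))\to\Phi(B(Q))$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $N=N(Q)$. Containment between Hodge submodules can be checked on the underlying perverse sheaves. Note also that proposition \ref{prop:beilinson} applies to both $Q$ and $Q(-D)$, because $\OO(m)$ has no higher cohomology when $m\ge -n$.

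Multiplication by $\delta$ is injective on twisted sections of $Q$ and has degree $n+2$. So its kernel on $N$ is $N'=\bigoplus_{t>n}N_t$. By lemma \ref{lemma:delta} and exactness of $j_!$, the kernel in (1) lies in $j_!V_{N'}$. This module is negligible by lemma \ref{lemma:negl}. Therefore
$$\Phi(B(Q))\cong\Phi(j_!V_N)\cong K(N)(-D)\cong Q .$$
Naturality can be checked over $U$, where it follows from proposition \ref{prop:beilinson}.

We have $N(Q(-D))=\delta N$. By exactness of $j_*$, the submodule $A(Q)$ is the image of $\delta$ acting on $j_*V_N$. Lemma \ref{lemma:delta} says that $\delta$ annihilates $j_*V_N/B(Q)$. This proves (2).

For (3), consider
$$\Phi(A(Q))\to\Phi(B(Q))\to\Phi(j_*V_N).$$
By \eqref{eq:log}, proposition \ref{prop:beilinson} and part (1), these three objects are the vector bundles $Q$, $Q$ and $Q(D)$. The second arrow and the composite both agree over $U$ with the inclusion $Q\subset Q(D)$. So the first arrow is an endomorphism of $Q$ which is the identity over $U$. It is therefore the identity.
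\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Saito's theorem gives (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is trivial. Assume (c).

By Beilinson \cite{beilinson1}, $G$ is represented by a bounded complex $Q^\dt$ whose terms are sums of copies of $\OO(1),\ldots,\OO(n+1)$. For $t\ge -n-1$, the terms of $Q^\dt(t)$ have no higher cohomology. So for $0\le t\le n$,
$$H^a\bigl(N(Q^\dt)\bigr)_t=H^a(G(t+1)),\qquad H^a\bigl(N(Q^\dt(-D))\bigr)_t=H^a(G(t-n-1)).$$
By (c), the first group vanishes for $a>0$, and the second for $a<0$.

Put $A^\dt=A(Q^\dt)$ and $B^\dt=B(Q^\dt)$. Lemma \ref{lemma:negl} and exactness of $j_*$ show that $H^a(A^\dt)$ is negligible for $a<0$. In the same way, $H^a(j_!V_{N(Q^\dt)})$ is negligible for $a>0$. By lemma \ref{lemma:AB}(1), so is $H^a(B^\dt)$ for $a>0$.

By lemma \ref{lemma:AB}(2), we can form the subcomplex
$$C^\dt=\bigl[\cdots\to A^{-2}\to A^{-1}\to B^0\to B^1\to\cdots\bigr]\subseteq B^\dt .$$
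For $a>0$ we have $H^a(C^\dt)=H^a(B^\dt)$. For $a<0$ we have $H^a(C^\dt)=H^a(A^\dt)$, where the case $a=-1$ uses the injectivity of $A^0\to B^0$. So all cohomology of $C^\dt$ outside degree zero is negligible. Define
$$M=H^0(C^\dt)=\ker(B^0\to B^1)\big/\operatorname{im}(A^{-1}\to B^0).$$
Then
$$\Phi(M)\cong\Phi(C^\dt)\cong\Phi(B^\dt)\cong Q^\dt\cong G .$$
The second isomorphism follows from lemma \ref{lemma:AB}(3), applied term by term. For the third, each $\Phi(B^a)$ is a complex in nonpositive degrees, and it maps quasi-isomorphically to its zeroth cohomology sheaf $Q^a$, compatibly with the differentials.

Since $M$ is a subquotient of $j_*V_{N(Q^0)}$, its composition factors are among those listed in the proof of lemma \ref{lemma:negl}, for various $t$. If $G$ is defined over $\Q$, we can choose $Q^\dt$ over $\Q$, and then every module and map above is rational.
\end{proof}

\section{Proof of theorem \ref{thm:local}}

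We begin with open subsets of projective space.

\begin{lemma}\label{lemma:extend}
Let $Y=\PP^n-E$, where $E$ is a hypersurface. Let $G$ be a complex of free $\OO_Y$-modules of finite rank in degrees $-n,\ldots,0$. Then $G\cong\Phi(M)|_Y$ for a Hodge module $M$ on $\PP^n$.
\end{lemma}

\begin{proof}
By clearing denominators, extend $G$ to a complex $\bar G$ of sums of line bundles on $\PP^n$, in the same degrees. Very positive twists of its terms have only $H^0$, and very negative twists have only $H^n$. So we can fix $m>0$ such that, for all $i>0$ and $|t|\le n+1$,
$$H^i(\bar G(mE)(t))=0,\qquad H^{-i}(\bar G(-mE)(t))=0 .$$
Represent $\bar G(-mE)$ by a bounded complex $Q^\dt$ with terms in $\mathcal L$, and put
$$G'=\bigl[\cdots\to Q^{-2}\to Q^{-1}\to Q^0(2mE)\to Q^1(2mE)\to\cdots\bigr].$$
Then $G'|_Y\cong G$. For $|t|\le n+1$, the cohomology of $G'(t)$ is computed by global sections. As in the previous proof, it agrees with that of $\bar G(mE)(t)$ in positive degrees, and with that of $\bar G(-mE)(t)$ in negative degrees. So $G'$ satisfies condition (c) of theorem \ref{thm:main}.
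\end{proof}

\begin{proof}[Proof of theorem \ref{thm:local}]
Both $\Phi(M)$ and its dual $R\mathcal Hom(\Phi(M),\omega_X[n])\cong\Phi(\mathbb DM)$ have cohomology in nonpositive degrees. Looking at minimal free complexes over the local rings, we see that $\Phi(M)$ has amplitude in $[-n,0]$. The same then holds for its direct summands.

Conversely, suppose that $G$ has amplitude in $[-n,0]$, and let $x\in X$. Choose a proper closed subset $Z$ containing $x$ such that $G|_{X-Z}$ is a direct sum of shifts of $\OO_{X-Z}$. We use Gabber's presentation lemma \cite[thm 3.1.1]{chk}. It says that, after shrinking $X$ around $x$, there is an \'etale map $f:X\to Y$ to an open subset of $\mathbb A^n$ such that $f|_Z$ is a closed immersion and $f^{-1}(f(Z))=Z$.

Thus $X$ and $Y-f(Z)$ form an elementary Nisnevich cover of $Y$, with overlap $X-Z$. Perfect complexes glue along such covers \cite[\S5]{hr}. Gluing $G$ to the corresponding sum of shifts of $\OO_{Y-f(Z)}$ gives a complex $G_Y$ with $f^*G_Y\cong G$. It has amplitude in $[-n,0]$ near $f(x)$, by faithful flatness. On a smaller neighbourhood of $f(x)$, lemma \ref{lemma:extend} gives $G_Y\cong\Phi(M)$. So $G\cong\Phi(f^*M)$ near $x$.

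Finally, let $X$ be affine, and assume (a). Cover $X$ by finitely many principal open sets $\{g_\alpha\ne0\}$ on which $G\cong\Phi(M_\alpha)$, and extend each $M_\alpha$ to a Hodge module on $X$. Clearing denominators in these isomorphisms and their inverses gives maps
$$G\to\Phi(M_\alpha)\to G$$
on $X$ whose composites are multiplication by $g_\alpha^{m}$, for some $m$. The $g_\alpha^m$ generate the unit ideal, so the identity of $G$ factors through $\Phi(\bigoplus M_\alpha)$.
\end{proof}

\section{Proof of theorem \ref{thm:pure}}

A sheaf on $\PP^n$ is \emph{supernatural} with integer roots $r_1>\cdots>r_s$ if each twist has cohomology in at most one degree, and its Hilbert polynomial is a positive multiple of $\prod(t-r_a)$. The roots determine the table of numbers $h^i$ of its twists up to a scalar. When $t$ is not a root, the twist by $t$ has its cohomology in degree $\#\{a\mid r_a>t\}$.

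Eisenbud and Schreyer \cite{es2} proved that the table of any coherent sheaf is a convergent sum, with positive coefficients, of supernatural tables with $s\le n$. For a vector bundle, the sum is finite, the coefficients are rational, and $s=n$ throughout \cite{es1}.

\begin{proof}[Proof of theorem \ref{thm:pure}]
Each table in the expansion for $\cF$ has no higher cohomology in positive twists. So its positive roots are $k,k-1,\ldots,1$ for some $k\ge0$. It is enough to realize a multiple of one such table.

Let $Y=\PP^k\times(\PP^1)^{s-k}$, and choose a finite map $f:Y\to\PP^s\subseteq\PP^n$ with $f^*\OO(1)=\OO(1,\ldots,1)$. For $a>k$, take the rank one local system on $\PP^1$ with monodromy $-1$ at $2(1-r_a)$ points. It is the anti-invariant part of a double cover, and its Hodge module has
$$Gr_F^1\DR=\omega_{\PP^1}(1-r_a)=\OO(-r_a-1).$$
Let $M'$ be the external product of $\C_{\PP^k}[k]$ with these modules. Then
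$$Gr_F^s\DR(f_*M')=f_*\bigl(\omega_{\PP^k}\boxtimes\OO(-r_{k+1}-1)\boxtimes\cdots\boxtimes\OO(-r_s-1)\bigr).$$
By the K\"unneth formula, this sheaf is supernatural with the given roots. So the pure module $f_*M'(s)$ realizes the table. When $\cF$ is a vector bundle, all these modules have the same weight, and we clear denominators and take their direct sum.
\end{proof}

\section{Proof of theorem \ref{thm:cone}}

Work in the ring $K_0(\PP^n)\otimes\Q(y)$. Put $q=[\OO(-1)]$, and
$$u_d=-\frac{1-q^d}{1-yq^d},\qquad u=u_1 .$$
For a general hypersurface $i:H\to\PP^n$, the object $M_H=i_*i^*M[-1]$ is a Hodge module.

\begin{lemma}\label{lemma:restrict}
If $H$ is general of degree $d$, then $\mc(M_H)=u_d\mc(M)$.
\end{lemma}

\begin{proof}
Since $H$ is noncharacteristic, $i^*M[-1]$ is given by the ordinary restriction of the filtered left $D$-module \cite[2.25]{saito}. The sequences
$$0\to\Omega_H^{a-1}(-d)\to\Omega^a_{\PP^n}|_H\to\Omega^a_H\to0$$
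therefore give distinguished triangles
$$Gr_F^{p-1}\DR(M_H)\otimes\OO(-d)\to Gr_F^p\DR(M)\otimes^L\OO_H\to Gr_F^p\DR(M_H)[1].$$
So $(1-q^d)\mc(M)=(yq^d-1)\mc(M_H)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:cone}]
Every sum in the statement is the class of a direct sum of Tate twists of the $\C_{\PP^k}[k]$. We prove the converse.

Put $e_k=\mc(\C_{\PP^k}[k])=u^{n-k}e_n$. These classes form a basis, since $e_n$ has nonzero rank $(y-1)^n$. We have $\chi(e_k)=(-1)^k(1+y+\cdots+y^k)$, which is the coefficient of $T^k$ in $1/((1+T)(1+yT))$. It follows that the coefficient of $e_k$ in $\mc(M)$ is
$$c_k=\chi\bigl((1+u)(1+yu)u^k\mc(M)\bigr).$$

Let $M'$ be obtained from $M$ by restricting to $k$ general hyperplanes in turn, so that $\mc(M')=u^k\mc(M)$. Let $\alpha$ and $\beta$ be the inclusions of the complements of two further general hyperplanes. If $\gamma$ is the inclusion of the complement of a general hyperplane $H$, any Hodge module $P$ fits into exact sequences
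$$0\to P_H\to\gamma_!\gamma^*P\to P\to0,\qquad 0\to P\to\gamma_*\gamma^*P\to P_H\otimes\C(-1)\to0 .$$
So $M''=\beta_*\beta^*\alpha_!\alpha^*M'$ has class $(1+u)(1+yu)u^k\mc(M)$.

By transversality, we also have $M''\cong\alpha_!\alpha^*\beta_*\beta^*M'$. Artin vanishing on the two affine complements shows that $M''$ has cohomology only in degree zero; this is Beilinson's argument \cite[lemma 3.3]{beilinson2}. By strictness of the Hodge filtration,
$$c_k=\sum_p\dim Gr_F^pH^0(\PP^n,M'')\,y^p,$$
and the coefficients are nonnegative integers.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:hopf}]
The construction above gives $c_k=0$ for $k>m+c$. By lemma \ref{lemma:restrict} and linearity, we may therefore assume that $M=\C_{\PP^k}[k]$ with $c\le k\le m+c$. Then $Y=X\cap\PP^k$ is a smooth complete intersection of dimension $l=k-c$, and the degree hypothesis makes $\omega_Y$ effective. For $0\le p\le l$, the number in question is
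$$(-1)^{l-p}\chi(\Omega^p_Y)=h^{p,l-p}_{prim}(Y)+(-1)^l .$$
This is positive when $l$ is even. When $l$ is odd, $h^{l,0}(Y)>0$ implies that every $h^{p,l-p}(Y)$ is positive \cite[thm 2.5]{sga7}.
\end{proof}

\section{Other varieties}

Theorem \ref{thm:main} does not hold as stated on all projective varieties. Let $G$ be a stable bundle of rank $2$ and degree $-1$ on an elliptic curve. It satisfies \eqref{eq:KS} for every ample $L$, but $\chi(G)=-1$. The generic vanishing theorem of Popa and Schnell \cite{ps} gives $\chi(\Phi(M))\ge0$ for every Hodge module on an abelian variety. For this reason, the module in corollary \ref{cor:higgs} cannot in general be chosen to come from $X$.

Several questions remain open. We do not have a global characterization on other varieties. We do not know whether $M$ in theorem \ref{thm:main} can be taken pure, since theorem \ref{thm:pure} concerns only dimensions. Nor do we know whether $M$ can be taken rational when $G$ is not defined over $\Q$. Finally, our results do not settle the question at the end of \cite{arapura}, of which variations of Hodge structure are stationary, or the conjecture of \cite{amw} in general.

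\begin{thebibliography}{99}

\bibitem{amss} P. Aluffi, L. Mihalcea, J. Sch\"urmann, C. Su, \emph{From motivic Chern classes of Schubert cells to their Hirzebruch and CSM classes}, arXiv:2212.12509.

\bibitem{arapura} D. Arapura, \emph{Kodaira-Saito vanishing via Higgs bundles in positive characteristic}, J. Reine Angew. Math. 755 (2019).

\bibitem{ahl} D. Arapura, F. Hao, H. Li, \emph{Vanishing theorems for parabolic Higgs bundles}, Math. Res. Lett. 26 (2019).

\bibitem{amw} D. Arapura, L. Maxim, B. Wang, \emph{Hodge-theoretic variants of the Hopf and Singer conjectures}, arXiv:2310.14131.

\bibitem{beilinson1} A. Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).

\bibitem{beilinson2} A. Beilinson, \emph{On the derived category of perverse sheaves}, in Lecture Notes in Math. 1289, Springer (1987).

\bibitem{beilinson3} A. Beilinson, \emph{How to glue perverse sheaves}, in Lecture Notes in Math. 1289, Springer (1987).

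\bibitem{bsy} J.-P. Brasselet, J. Sch\"urmann, S. Yokura, \emph{Hirzebruch classes and motivic Chern classes for singular spaces}, J. Topol. Anal. 2 (2010).

\bibitem{bd} D. Brotbek, L. Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. 212 (2018).

\bibitem{chk} J.-L. Colliot-Th\'el\`ene, R. Hoobler, B. Kahn, \emph{The Bloch-Ogus-Gabber theorem}, in Fields Inst. Commun. 16 (1997).

\bibitem{sga7} P. Deligne, \emph{Cohomologie des intersections compl\`etes}, SGA 7 II, expos\'e XI, Lecture Notes in Math. 340, Springer (1973).

\bibitem{dp} A. Deopurkar, A. Patel, \emph{Vector bundles and finite covers}, Forum Math. Sigma 10 (2022).

\bibitem{dk} I. Dolgachev, M. Kapranov, \emph{Arrangements of hyperplanes and vector bundles on $\PP^n$}, Duke Math. J. 71 (1993).

\bibitem{es1} D. Eisenbud, F.-O. Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. 22 (2009).

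\bibitem{es2} D. Eisenbud, F.-O. Schreyer, \emph{Cohomology of coherent sheaves and series of supernatural bundles}, J. Eur. Math. Soc. 12 (2010).

\bibitem{ggm} A. Galligo, M. Granger, P. Maisonobe, \emph{$\mathcal D$-modules et faisceaux pervers dont le support singulier est un croisement normal}, Ann. Inst. Fourier 35 (1985).

\bibitem{hz} R. Hain, S. Zucker, \emph{Unipotent variations of mixed Hodge structure}, Invent. Math. 88 (1987).

\bibitem{hr} J. Hall, D. Rydh, \emph{Perfect complexes on algebraic stacks}, Compos. Math. 153 (2017).

\bibitem{kollar} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves II}, Ann. of Math. 124 (1986).

\bibitem{ps} M. Popa, C. Schnell, \emph{Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma 1 (2013).

\bibitem{sabbah} C. Sabbah, \emph{Kodaira-Saito vanishing for the irregular Hodge filtration}, arXiv:2401.00968.

\bibitem{saito} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

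\bibitem{schnell} C. Schnell, \emph{On Saito's vanishing theorem}, Math. Res. Lett. 23 (2016).

\bibitem{ssw} J. Sch\"urmann, C. Simpson, B. Wang, \emph{A new generic vanishing theorem on homogeneous varieties and the positivity conjecture for triple intersections of Schubert cells}, Compos. Math. 161 (2025).

\end{thebibliography}

\end{document}
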